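\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Nonlinear Landau damping for the relativistic\\ Vlasov--Maxwell system on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping for the relativistic Vlasov--Maxwell system on $\T^3$ near isotropic decreasing equilibria, including the Maxwell--J\"uttner distribution at any temperature, for all periods outside a discrete set. The system carries undamped waves, so damping cannot hold for all data. We show that every small Gevrey perturbation of the distribution function, corrected in a fixed finite-dimensional space, can be completed by exactly one small electromagnetic field that is damped in a gliding Gevrey norm. This field decays like $e^{-\lambda t^{1/3}}$, and the particles scatter to free transport. For the relativistic Vlasov--Poisson system on a small torus, the same proof gives damping for all small data.
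\end{abstract}

\section{Introduction}

We consider the relativistic Vlasov--Maxwell system (RVM) on $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{RVM}
\left\{
\begin{array}{l}
\partial_t f+v\cdot\nabla_x f+(E+v\times B)\cdot\nabla_p f=0,\\[2pt]
\partial_t E=\nabla\times B-\int_{\R^3} vf\,dp,\qquad \nabla\cdot E=\int_{\R^3} f\,dp-\rho_0,\\[2pt]
\partial_t B=-\nabla\times E,\qquad \nabla\cdot B=0.
\end{array}\right.
\end{equation}
Here $f(t,x,p)$ is the density of charged particles at position $x\in\T^3$ with momentum $p\in\R^3$, and $\rho_0>0$ is the density of a fixed neutralising background. The speed of light is one, and
\[
\gamma=\sqrt{1+|p|^2},\qquad v=\frac p\gamma,\qquad w=\frac1\gamma ,
\]
so that $(v,w)$ ranges over the upper half of the unit sphere $S^3\subset\R^4$. If one sets $B=0$, requires $E$ to be a gradient and keeps only the law of Gauss, one gets the relativistic Vlasov--Poisson system (RVP).

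Our subject is the long-time behaviour of \eqref{RVM} near an equilibrium $f=\mu(p)$, $E=B=0$, with $\int\mu\,dp=\rho_0$. The norms $\|\cdot\|_\theta$ are Gevrey norms, defined in \eqref{gevrey}. We make two assumptions.
\begin{itemize}
\item[(H1)] $\mu=\varphi(\gamma)$ with $\varphi'<0$, and $\|\varphi(\gamma)\|_{\theta_0}+\|\varphi'(\gamma)\|_{\theta_0}<\infty$ for some $\theta_0>0$.
\item[(H2)] No $k\in\Z^3$ has length $k_*$, where
\[
k_*^2=\int_{\R^3}\frac{v_1^2}{1-v_1^2}\,|\varphi'(\gamma)|\,dp .
\]
\end{itemize}
The Maxwell--J\"uttner distribution $\mu=c\,e^{-\gamma/T_0}$ satisfies (H1) for all $c,T_0>0$, by Cauchy's estimates for the function $e^{-1/(T_0w)}$. A torus of period $2\pi\ell$ is reduced to $\T^3$ by a scaling that multiplies $\mu$ by $\ell^2$. Thus (H2) only excludes a discrete set of periods.

For the non-relativistic Vlasov--Poisson system, L.~Landau \cite{Landau} found that the linearised electric field decays. E.~Caglioti and C.~Maffei \cite{CM} constructed damped solutions of the nonlinear problem, and C.~Mouhot and C.~Villani \cite{MV} proved damping on the torus for all small analytic perturbations of a stable equilibrium. J.~Bedrossian, N.~Masmoudi and C.~Mouhot \cite{BMM} reached all Gevrey indices above $1/3$, and E.~Grenier, T.~Nguyen and I.~Rodnianski \cite{GNR} gave a short proof with the generator functions of \cite{GN}. The endpoint $1/3$ is due to A.~Ionescu, B.~Pausader, X.~Wang and K.~Widmayer \cite{IPWW}. A.~Gagnebin and M.~Iacobelli \cite{GI} treated nonlinear field equations $-\Delta U+\beta U+h(U)=\rho$, for which the field is no longer a Fourier multiplier applied to the density.

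Relativity brings two new features. First, velocities are bounded, so that $f$ is not analytic in $v$ and exponential decay is not to be expected. Second, a wave whose phase velocity exceeds one resonates with no particle and is not damped. B.~Young \cite{Y1} studied both effects for the linearised (RVP) system, where undamped Langmuir waves exist for $|k|<k_*$. In \cite{Y2} he obtained nonlinear damping for (RVP) on small tori, under a priori assumptions on the solution: global existence, continuity of its norms, and a reverse Poincar\'e inequality for all times.

For (RVM) there are undamped light waves at every wave number, and much less is known. D.~Han-Kwan, T.~Nguyen and F.~Rousset \cite{HKNR2} analysed the linearised system on $\R^3$, where these waves disperse. See M.~Smith \cite{Smith} for a recent linear result with Newtonian transport. On the torus the waves do not disperse. There, the closest nonlinear result is \cite{HKNR1}, which gives stability for well-prepared data on long finite time intervals when the speed of light is large. The preprint of X.~Ma \cite{Ma} concerns a non-relativistic model in which the electric induction is assumed to vanish. G.~Miloshevich and J.~Burby \cite{MB} constructed, as a formal power series, a ``dark'' manifold of solutions that emit no light. To our knowledge, no nonlinear Landau damping theorem was known for the full system \eqref{RVM}.

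Such a theorem cannot cover all small data. For example, $f=\mu(p-P(t))$, $E=\dot P$, $B=0$ is a solution whenever $\ddot P=-\int v(p+P)\mu(p)\,dp$, and it is periodic in time if $P$ moves on a line through the origin. The question is therefore which data are damped. We answer it here: the distribution function can be prescribed freely up to finitely many conditions, and it determines the electromagnetic field.

\subsection{Notation}

We write $\wh\psi_k=(2\pi)^{-3}\int_{\T^3}\psi\,e^{-ik\cdot x}dx$ and $\jb{\xi,\zeta}=(1+|\xi|^2+|\zeta|^2)^{1/2}$. We set
\[
\Phi=(E,B),\qquad L\Phi=E+v\times B,\qquad H=D_pv=w(I-v\otimes v).
\]
For $k\ne0$, let $n=k/|k|$, $P_\parallel=n\otimes n$ and $P_\perp=I-P_\parallel$.

Let $\mathcal O=\T^3\times\{(v,w)\in\R^4:\ |(v,w)|<3,\ w>0\}$. The norm $\|\psi\|_\theta$ of a function $\psi(x,p)$ is the infimum of the numbers $A$ such that $\psi(x,p)=\widetilde\psi(x,v(p),w(p))$ for some $\widetilde\psi\in C^\infty(\mathcal O)$ with
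\begin{equation}\label{gevrey}
|\partial^\alpha\widetilde\psi(x,v,w)|\le A\,\theta^{-|\alpha|}(|\alpha|!)^2e^{-\theta/w}\qquad\text{for all }\alpha\in\mathbb N^7 .
\end{equation}
For instance, a function of Gevrey index $1/2$ (the class $G^2$) with compact support in $p$ has finite norm for small $\theta$.

For $k\in\Z^3$, $t\ge0$ and a parameter $\lambda>0$, put $[k]=\max\{1,|k|\}$ and
\begin{equation}\label{weight}
\begin{gathered}
N(k,t)=\max\big\{[k]^{1/2},([k]t)^{1/3}\big\},\qquad \Omega(k,t)=\lambda\,G\big(N(k,t),[k]\big),\\
G(N,r)=N+\tfrac1{10}\sqrt{N\min\{N,r\}} .
\end{gathered}
\end{equation}
The generator function of a field is
\[
F_z[\Phi]=\sup_{k\in\Z^3,\ t\ge0}e^{z\Omega(k,t)}|\wh\Phi_k(t)|,\qquad 0<z\le1 .
\]
Finally, $\mathcal Q$ is the finite-dimensional space of real functions
\[
q=|\varphi'(\gamma)|\Big(q_0\cdot v+\sum_{0<|k|<k_*}(q_k+q_k'\,n\cdot v)\,e^{ik\cdot x}\Big),\qquad q_0\in\R^3,\quad q_k,q_k'\in\C .
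\]
If $k_*<1$, then $\mathcal Q$ has dimension three and only serves to adjust the total current.

Constants are chosen in the order $\mu,\theta,\lambda,\eps$. The letters $C,c$ denote positive constants that may depend on $\mu,\theta,\lambda$, but not on $\eps$, on frequencies or on times. The number $\eps$ is always sufficiently small.

\subsection{Main results}

\begin{thm}\label{main}
Assume (H1) and (H2), and let $0<\theta<\theta_0$. There is $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0]$ there are $\eps_0,\eps_1,C>0$ with the following properties. Let $f^0$ be real, with $\iint f^0dx\,dp=0$ and $\|f^0\|_\theta\le\eps_0$.
\begin{itemize}
\item[(i)] The system \eqref{RVM} has exactly one classical solution on $[0,\infty)$ such that $f(0)=\mu+f^0+q$ for some $q\in\mathcal Q$ and
\begin{equation}\label{damped}
\|q\|_\theta\le\eps_1,\qquad |\wh E_k(t)|+|\wh B_k(t)|\le\eps_1e^{-\lambda N(k,t)}\quad\text{for all }k\in\Z^3,\ t\ge0 .
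\end{equation}
\item[(ii)] This solution satisfies \eqref{damped} with $C\|f^0\|_\theta$ in place of $\eps_1$. In particular, $E$ and $B$ are $O(e^{-\lambda t^{1/3}/2})$ in every $C^j(\T^3)$. There is a function $f_\infty$ such that
\begin{equation}\label{scatter}
|f(t,x+tv,p)-f_\infty(x,p)|\le C\|f^0\|_\theta\,e^{-\lambda t^{1/3}/4}e^{-\theta\gamma},
\end{equation}
and $f(t)$ converges weakly in $L^2$ to the average of $f_\infty$ over $\T^3$.
\item[(iii)] The solutions associated with $f_1^0$ and $f_2^0$ satisfy
\[
\|q_1-q_2\|_\theta+F_{1/2}[\Phi_1-\Phi_2]\le C\|f^0_1-f_2^0\|_\theta .
\]
\end{itemize}
\end{thm}

Thus the initial data of the damped solutions form a Lipschitz graph over a space of distribution functions of finite codimension. For the Maxwell--J\"uttner equilibrium, $f$ is nonnegative as soon as $f^0\ge-\mu/2$. In the electrostatic case on a small torus there are no undamped waves, and we get a result that needs none of the a priori assumptions of \cite{Y2}.

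\begin{thm}\label{rvp}
Assume (H1) and $k_*<1$. Then, for $\theta$, $\lambda$ and $f^0$ as in Theorem \ref{main}, the (RVP) system has a global classical solution with $f(0)=\mu+f^0$, and it has all the properties in part (ii).
\end{thm}

\begin{rem}
Damping is understood in the sense of \eqref{damped}, that is, decay in a gliding norm as in \cite{MV,BMM,GNR}. We do not describe the long-time behaviour of the other solutions, and we do not claim that the Gevrey index of the data is optimal.
\end{rem}

The starting point of the proof is the idea of \cite{GI}. A nonlinear term in the field equation is harmless if it is a product of macroscopic quantities, because the generator function is an algebra norm. One can then close the estimates on the field instead of the density. We show that, for decaying solutions, Maxwell's equations are equivalent to a law of this type:
\[
\wh\Phi_k(t)=\frac1{|k|}\big(\text{moments of }\wh f_k(t)\big)+\mathcal H_k(t).
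\]
The term $\mathcal H$ takes the place of $h(U)$. It is an integral over the \emph{future} of products of the field with moments of $f$. Its derivation combines the Lyapunov--Perron method with a Fourier version of the integration by parts of R.~Glassey and W.~Strauss \cite{GS}. It is important to use the wave frequencies of the unknown final state, and to know that they are real.

Since $\mathcal H$ looks into the future, a bootstrap in time is not available and $\Omega$ has to be nondecreasing in $t$. Moreover, as a function of $v$, the Maxwell--J\"uttner distribution only has Gevrey index $1/3$, the critical index for plasma echoes. We therefore estimate the moments directly from the characteristics, with no loss in the weight. We expand around the low frequencies of the field, for which the flow is analytic, and shift contours. The second term of $G$ adapts the idea of \cite{IPWW} that the critical index calls for a weight that is not a product. The joint use of $v$ and $w$ appears in Eulerian form in \cite{Y2}. Analytic approximation and almost analytic extensions \cite{Dynkin} are classical tools.

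Section \ref{sec:tech} contains the estimates on the weight and on the characteristics. In Section \ref{sec:lin} we reduce Maxwell's equations and solve the linear problem. Section \ref{sec:nonlin} contains the nonlinear estimates and the proofs of the two theorems.

\section{Technical Lemmas}\label{sec:tech}

The function $G$ is homogeneous of degree one and nondecreasing in each variable, and $G(N,r)/N$ is nonincreasing in $N$. Hence $\Omega$ is nondecreasing in $[k]$ and $t$, and for $s\le t$,
\begin{equation}\label{basic}
\lambda N\le\Omega\le1.1\lambda N,\qquad N\ge\tfrac12\big([k]^{1/2}+t^{1/3}\big),\qquad \Omega(k,t)-\Omega(k,s)\le1.1\lambda\big([k](t-s)\big)^{1/3}.
\end{equation}
The first lemma is our version of the algebra property \cite[Lemma 2.1]{GI}. It also gains decay in time.

\begin{lem}\label{algebra}
For $z\in[\frac12,1]$, $k\in\Z^3$ and $t\ge0$,
\[
\sum_{l\in\Z^3}\frac{[l]}{[k]}\,e^{z(\Omega(k,t)-\Omega(l,t)-\Omega(k-l,t))}\le Ce^{-\lambda t^{1/3}/16}.
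\]
\end{lem}

\begin{proof}
Fix $t$ and view $\Omega$ as a function of $r=[k]\ge1$. Since $N/r^{1/2}$ is nonincreasing, so is $\Omega(r)/r^{3/4}$. Let $a\ge b$ be the two numbers $[l]$ and $[k-l]$. Then
\[
\Omega([k])\le\Omega(a+b)\le\Big(1+\frac{3b}{4a}\Big)\Omega(a)\le\Omega(a)+\tfrac34\Omega(b).
\]
Also $[l]\le2b[k]$. By \eqref{basic}, each term is at most $2b\,e^{-\lambda(b^{1/2}+t^{1/3})/16}$, and we can sum in $l$.
\end{proof}

The next lemma controls the echoes. For $k\ne0$, $l\in\Z^3$ and $0\le s\le t$, put
\begin{equation}\label{xizeta}
\xi=k-l,\qquad \zeta=kt-ls=k(t-s)+s\xi .
\end{equation}
Let $\kappa=0$ if $\Omega(l,s)>2\Omega(k,t)$. Otherwise let
\begin{equation}\label{kappa}
\kappa=\min\Big\{1,\frac{|\xi|}{|k|}\Big\}\ \text{ if }t\le|k|^{1/2},\qquad \kappa=\min\Big\{1,\frac{|\zeta|}{|k|t}\Big\}\ \text{ if }t>|k|^{1/2}.
\end{equation}
Define
\[
\mathcal K(k,t;l,s)=\big(1+|k|(t-s)\big)\jb{\xi,\zeta}^{-8}e^{-\kappa\Omega(k,t)} .
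\]

\begin{lem}\label{echo}
For $z\in[\frac12,1]$, $k\ne0$ and $t\ge0$,
\[
\sum_{l\in\Z^3}\int_0^t\mathcal K(k,t;l,s)\,e^{-z\Omega(l,s)}ds\le C|k|\,e^{-z\Omega(k,t)} .
\]
\end{lem}

\begin{proof}
Let $t>0$, $r=|k|$, $N=N(k,t)$ and $X=\Omega(l,s)-(1-\kappa)\Omega(k,t)$. It is enough to bound
\begin{equation}\label{echosum}
\sum_l\int_0^t(1+t-s)\jb{\xi,\zeta}^{-8}e^{-zX}ds .
\end{equation}
If $\Omega(l,s)>2\Omega(k,t)$, then $X\ge\lambda N$. Otherwise, both cases of \eqref{kappa} give $[l]\ge(1-\kappa)r$ and $N(l,s)\ge(1-\kappa)N$, so $X\ge0$ by the homogeneity of $G$.

If $\xi=0$ or $|\zeta|>t/4$, then $t-s\le4|\zeta|$. The integrand is then at most $C\jb\xi^{-4}\jb{t-s}^{-3}$, which gives a bounded contribution.

Now let $\xi\ne0$ and $|\zeta|\le t/4$. In particular $l\ne0$ and $s>0$. We claim that
\begin{equation}\label{resonant}
te^{-zX}\le Cr^2 .
\end{equation}
Since $t/r^2\le(N/r)^3$, this is clear if $N<2r$ or $X\ge\lambda N$. In the remaining case, $t>r^{1/2}$ and $\kappa=|\zeta|/(rt)\le1/4$. By \eqref{xizeta}, $r(t-s)\ge s-t/4$, so that $t\ge s(1+\frac1{2r})$. As $|l|s\ge(1-\kappa)rt$, we get $|l|\ge(1-\kappa)(r+\frac12)$. Therefore
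\[
X\ge\lambda(1-\kappa)\big(G(N,r+\tfrac12)-G(N,r)\big)\ge c\sqrt{N/r},
\]
and \eqref{resonant} follows. Using \eqref{xizeta} again, $r(t-s)\le2t|\xi|$, and so $(1+t-s)e^{-zX}\le Cr|\xi|$. Finally, $\int_\R\jb{\xi,\zeta}^{-8}ds\le C|l|^{-1}\jb\xi^{-7}$ and $r\le2|l||\xi|$. This part of \eqref{echosum} is thus at most $C\sum_\xi\jb\xi^{-5}$.
\end{proof}

We call \emph{symbol} any function
\[
m=\mathsf p(v,w)\,(\varpi-n'\cdot v)^{-j},
\]
where $\mathsf p$ is a monic monomial of degree at most five, $j\in\{0,1,2\}$, $n'\in\R^3$ is a unit vector, and $\varpi\in\C$ has $|\Re\varpi|\ge1$. For a function $\psi(p)$, we set
\[
M[\psi]=\sup_{m}\Big|\int_{\R^3}m\,\psi\,dp\Big| .
\]
If $(v,w)\in\C^4$ satisfies $v\cdot v+w^2=1$ and $|\Im(v,w)|\le\Re w$, then
\begin{equation}\label{denom}
|\varpi-n'\cdot v|\ge\tfrac12\big(1-|\Re v|^2\big)=\tfrac12\big((\Re w)^2-|\Im(v,w)|^2\big).
\end{equation}
In particular, at real points each derivative of a symbol is bounded by a power of $\gamma$, uniformly in the symbol.

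\begin{lem}\label{free}
There is $c_1>0$, depending only on $\theta$, such that for $k\in\Z^3$ and $\eta\in\R^3$,
\[
M\big[e^{-i\eta\cdot v}\wh\psi_k\big]\le C\|\psi\|_\theta\,e^{-c_1(|k|^{1/2}+|\eta|^{1/3})}.
\]
\end{lem}

\begin{proof}
Let $\widetilde\psi$ satisfy \eqref{gevrey} with $A=1$. Since $dp=w^{-5}dv$, we must estimate the Fourier transform of $\Psi(x,v)=w^{-5}m\,\widetilde\psi(x,v,w)$, where $w=(1-v\cdot v)^{1/2}$ and $|v|<1$.

Fix a real point $(v_0,w_0)$ and $j\ge1$. The $v$-derivatives of $\Psi$ of order $j$ at $v_0$ do not change if we replace $\widetilde\psi$ by its Taylor polynomial of degree $j$ in $(v,w)$ at that point. On the complex ball $|v-v_0|\le c\,w_0/(j+w_0^{-1})$, we have $|w-w_0|\le3c\min\{1/j,w_0\}$. If $c=c(\theta)$ is small, the polynomial is bounded there by $2e^{-\theta/w_0}$, and $|m|\le Cw_0^{-4}$. Cauchy's estimates give
\[
|\nabla_v^j\Psi(x,v_0)|\le C^{j+1}j!\,(j+w_0^{-1})^jw_0^{-j-9}e^{-\theta/w_0}\le C^{j+1}j^{3j}e^{-\theta/(2w_0)},
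\]
with $C=C(\theta)$. So $\Psi$ extends smoothly by zero. Integrating by parts and optimising in $j$, we get the bound $Ce^{-2c_1|\eta|^{1/3}}$. Integration by parts in $x$ gives $Ce^{-2c_1|k|^{1/2}}$. We take the geometric mean of the two.
\end{proof}

We turn to the characteristics of a given real field $\Phi$, which only has to be measurable in time. In the variables $u=(y,v,w)$, with $y=x-tv$, they solve
\begin{equation}\label{ode}
\dot u=\mathcal V(t,u):=\mathcal W(t,u)\Phi(t,y+tv),\qquad \mathcal W\Phi=\big(-tHL\Phi,\ HL\Phi,\ -w^2\,v\cdot E\big).
\end{equation}
The matrix $\mathcal W$ is polynomial, so \eqref{ode} makes sense on $\T^3\times\R^4$. Its flow preserves $\T^3\times S^3$, and on the physical half it preserves $dy\,dp$. Let $U_{s,t}(u)$ be the value at time $s$ of the solution that equals $u$ at time $t$. The solution of the Vlasov equation with datum $\psi$ has the profile
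\[
g(t,y,p):=f(t,y+tv,p)=\widetilde\psi\big(U_{0,t}(u)\big).
\]

\begin{lem}\label{flow}
\begin{itemize}
\item[(a)] Let $F_{1/20}[\Phi]\le\eps$, $0\le s\le t$ and $\varrho=\min\{1,t-s\}$. On $\{|(v,w)|\le2\}$,
\begin{equation}\label{flowest}
\|U_{s,t}-\mathrm{id}\|_{C^j}\le C_j\,\eps\varrho\jb s^{-4}\qquad\text{for all }j,
\end{equation}
and $1/w$ changes by at most $C\eps$ along a trajectory. The first two derivatives of $U_{t,0}$ and $U_{0,t}$ with respect to $\Phi$, for the norm $F_{1/20}$, are bounded in $C^1$ uniformly in $t$.
\item[(b)] Let $F_{1/2}[\Phi]+\|\psi-\mu\|_\theta\le\eps$. Then $g(t)$ has a limit $f_\infty$, and
\[
|g(t)-\mu|\le C\eps e^{-\theta\gamma},\qquad |g(t)-f_\infty|\le C\eps e^{-\lambda t^{1/3}/4}e^{-\theta\gamma}.
\]
For two such pairs $(\Phi_i,\psi_i)$, the differences of $g(t)-\mu$ and of $g(t)-f_\infty$ obey the same bounds, with $\eps$ replaced by
\begin{equation}\label{Delta}
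\Delta=F_{1/2}[\Phi_1-\Phi_2]+\|\psi_1-\psi_2\|_\theta .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
The vector field is linear in $\Phi$. By \eqref{basic}, on $\{|(v,w)|\le3\}$ it satisfies
\[
\|\mathcal V(\tau)\|_{C^j}\le C_jF_{1/20}[\Phi]\jb\tau^{-10},\qquad |\mathcal V(\tau)|\le CF_{1/2}[\Phi]e^{-\lambda\tau^{1/3}/3}.
\]
Part (a) follows from Gr\"onwall's lemma, applied to \eqref{ode} and its variational equations, and from $\frac d{dt}w^{-1}=v\cdot E$. By (a) and \eqref{gevrey}, we have $|g-\mu|\le C\eps e^{-\theta\gamma}$ and $|\nabla_ug|\le Ce^{-\theta\gamma}$. In the same way, $|g_1-g_2|+|\nabla_u(g_1-g_2)|\le C\Delta e^{-\theta\gamma}$. To finish (b), integrate $\partial_tg=-\mathcal V\cdot\nabla_ug$ from $t$ to infinity.
\end{proof}

\section{Linear Landau damping}\label{sec:lin}

In this section we rewrite Maxwell's equations in terms of wave amplitudes, and we invert the linear part of the resulting system. Let $X_z$ be the space of real fields, continuous in time, with $\nabla\cdot B=0$, $\wh B_0=0$ and $F_z[\Phi]<\infty$. We put $|\nu|_*=\sup_pe^{\theta\gamma}|\nu(p)|$, and $\nu$ always denotes a real function with $|\nu-\mu|_*\le C\eps$. Later, $\nu$ will be the spatial average of $f_\infty$.

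\subsection{Equation for the wave amplitudes}

Let $k\ne0$ and $|\Re\omega|>|k|$. Set
\[
m_\omega=\frac v{\omega-k\cdot v},\qquad T=I+\frac{k\otimes v}{\omega-k\cdot v},\qquad Z_\omega=D_pm_\omega=\frac{T^{\top}H}{\omega-k\cdot v}.
\]
The entries of $|k|m_\omega$ and $|k|Z_\omega L$ are linear combinations of symbols with bounded coefficients. We define the dispersion matrix, the amplitude and the source by
\begin{align*}
D_\nu(\omega)&=\omega^2I-|k|^2P_\perp-\int T^\top HT\,\nu\,dp,\\
b(\omega,t)&=\ell_\omega\wh\Phi_k-i\int m_\omega\wh f_k\,dp,\qquad \ell_\omega(E,B)=E-\frac1\omega\Big(k\times B-\int Z_\omega(v\times B)\,\nu\,dp\Big),\\
S(\omega,t)&=-i\int Z_\omega\big((f-\nu)L\Phi\big)^{\wedge}_k\,dp .
\end{align*}
The matrix $D_\nu$ is symmetric, and it is real for real $\omega$.

\begin{lem}\label{amplitude}
Let $f$ solve the Vlasov equation with a field $\Phi$ such that $\wh\Phi_k$ is $C^1$ in time. Let
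\[
\mathcal E=\Big(\partial_t\wh E_k-ik\times\wh B_k+\int v\wh f_k\,dp,\ \ \partial_t\wh B_k+ik\times\wh E_k\Big)
\]
be the defect in Maxwell's evolution equations. Then
\begin{equation}\label{beq}
\partial_tb+i\omega b=\frac i\omega D_\nu(\omega)\wh E_k+S+\ell_\omega\mathcal E .
\end{equation}
\end{lem}

\begin{proof}
The Vlasov equation gives
\[
(\partial_t+i\omega)\Big(-i\int m_\omega\wh f_k\,dp\Big)=\int v\wh f_k\,dp-i\int Z_\omega L\wh\Phi_k\,\nu\,dp+S .
\]
We add $(\partial_t+i\omega)\ell_\omega\wh\Phi_k$ and express $\partial_t\wh\Phi_k$ through $\mathcal E$. The current and the terms in $\wh B_k$ cancel. Apart from $S+\ell_\omega\mathcal E$, there remains
\[
\frac i\omega\Big(\omega^2\wh E_k+k\times(k\times\wh E_k)-\int Z_\omega\big(\omega\wh E_k+v\times(k\times\wh E_k)\big)\nu\,dp\Big).
\]
We conclude with the identity $\omega E+v\times(k\times E)=(\omega-k\cdot v)TE$.
\end{proof}

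For $\nu=\mu$ we can integrate by parts in $p$, using $\nabla_p\mu=\varphi'v$. The integral in $\ell_\omega$ vanishes, and the last display shows that $D_\mu=D_TP_\perp+D_LP_\parallel$ with
\begin{equation}\label{DTL}
D_T(\omega)=\omega^2-|k|^2-\int\frac{\omega\,v_2^2\,|\varphi'|}{\omega-|k|v_1}\,dp,\qquad D_L(\omega)=\omega^2-\int\frac{\omega\,v_1^2\,|\varphi'|}{\omega-|k|v_1}\,dp .
\end{equation}
These are the classical dispersion functions; compare \cite{HKNR2}. By parity, $\omega/(\omega-|k|v_1)$ may be replaced by $\omega^2/(\omega^2-|k|^2v_1^2)$ in both integrals. So $D_T$ and $D_L$ are even, and on $(|k|,\infty)$ their derivatives lie between $2\omega$ and $2\omega+C/|k|$. Moreover, $D_T(|k|)$ is a negative constant and $D_L(|k|)=|k|^2-k_*^2$. Hence $D_T$ has exactly one zero $\omega_T>|k|$. The function $D_L$ has one zero $\omega_L>|k|$ if $|k|<k_*$, and none otherwise. We put
\[
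a_T=\frac{2\omega_T}{D_T'(\omega_T)}\in[c,1],\qquad a_L=\frac{2\omega_L}{D_L'(\omega_L)}\in[c,1]\ \text{ if }|k|<k_*,\qquad a_L=0\ \text{ if }|k|>k_* .
\]

\subsection{Resolvent estimates}

The double zero $\omega_T$ may split when $\nu$ is not isotropic, so we work with contour integrals. Given constants $0<a<1<a'$ and $\tau\ge0$, let $\mathcal C^\pm_\tau$ be the positively oriented boundary of the rectangle
\[
|k|+\frac a{|k|}\le\pm\Re\omega\le|k|+\frac{a'}{|k|},\qquad |\Im\omega|\le\frac a{|k|\jb\tau}.
\]
For a bounded holomorphic function $h:\{|\Re\omega|>|k|\}\to\C^3$, define
\[
\mathcal A^\pm_\nu[h]=\frac1{2\pi i}\oint_{\mathcal C_0^\pm}2\omega\,D_\nu(\omega)^{-1}h(\omega)\,d\omega .
\]

\begin{lem}\label{resolvent}
One can choose $a$ and $a'$ so that the following holds for all $k\ne0$ and both signs.
\begin{itemize}
\item[(a)] The poles $\omega_j$ of $2\omega D_\nu^{-1}$ inside $\mathcal C_0^\pm$ are real and simple, and there is none on $\mathcal C_0^\pm$. The residues $\mathsf R_j$ satisfy $\mathsf R_jD_\nu(\omega_j)=D_\nu(\omega_j)\mathsf R_j=0$. For $\nu=\mu$,
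\[
\mathcal A_\mu^\pm[h]=a_TP_\perp h(\pm\omega_T)+a_LP_\parallel h(\pm\omega_L).
\]
\item[(b)] For $\tau\ge0$,
\[
\big|\mathcal A_\nu^\pm[e^{i\omega\tau}h]\big|\le C\jb\tau\sup|h|,\qquad \big|(\mathcal A_{\nu_1}^\pm-\mathcal A^\pm_{\nu_2})[e^{i\omega\tau}h]\big|\le C\jb\tau^2|\nu_1-\nu_2|_*\sup|h| .
\]
\item[(c)] Let $P=P_\perp$ if $|k|>k_*$, and $P=I$ if $|k|<k_*$. Let $j$ run over the poles inside one of the two contours. If $x_j\in\operatorname{ran}\mathsf R_j$ and $P\sum_jx_j=0$, then every $x_j$ vanishes.
\end{itemize}
\end{lem}

\begin{proof}
Since $D_\nu$ is invariant under $(\omega,k)\mapsto(-\omega,-k)$, we only treat the sign $+$. By \eqref{denom},
\begin{equation}\label{Dlip}
|D_{\nu_1}-D_{\nu_2}|+|k|\,|\partial_\omega(D_{\nu_1}-D_{\nu_2})|\le C|\nu_1-\nu_2|_* .
\end{equation}
Let $\Re\omega>|k|$ and $\Im\omega>0$. Then $\omega^2/(\omega^2-|k|^2v_1^2)$ has nonpositive imaginary part, so $\Im D_\mu\ge2|k|\Im\omega$ as a symmetric matrix. By \eqref{Dlip} and reality on the real axis, $|\Im(D_\nu-D_\mu)|\le C\eps\Im\omega$. With the conjugate estimate, this gives
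\begin{equation}\label{herglotz}
|D_\nu(\omega)^{-1}|\le\frac1{|k|\,|\Im\omega|}.
\end{equation}
Hence the poles are real and simple.

By (H2), $D_\mu(|k|)^{-1}$ is bounded uniformly in $k$. On the left side of the rectangle, $|D_\mu(\omega)-D_\mu(|k|)|\le Ca$. On the right side, $\Re D_\mu\ge2a'-C$. So if $a$ is small and $a'$ is large, \eqref{Dlip} gives $|D_\nu^{-1}|\le C$ on both vertical sides. This proves (a).

For (b), we move the contour to $\mathcal C_\tau^+$. It has length at most $C/|k|$, and on it $|\omega|\le C|k|$, $|e^{i\omega\tau}|\le C$ and $|D_\nu^{-1}|\le C\jb\tau$. The second bound follows from the resolvent identity and \eqref{Dlip}.

For (c), let $d$ be the rank of $P$. Along the segment from $\mu$ to $\nu$, the determinant of $D$ does not vanish on the contour. So $\det D_\nu$ has $d$ zeros inside, with multiplicity, and $\sum_j\operatorname{rank}\mathsf R_j\le d$. By (b), $P\sum_j\mathsf R_j$ is within $C\eps$ of $a_TP_\perp+a_LP_\parallel$, so it has rank $d$. The map $(x_j)\mapsto P\sum x_j$ is therefore onto a space of dimension $d$, and its domain has dimension at most $d$. It is thus injective.
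\end{proof}

\subsection{The reduced field equations}

Let $\Phi\in X_1$, $q\in\mathcal Q$, and let $f^0$ be real with zero integral. Suppose that
\begin{equation}\label{small}
F_1[\Phi]+\|q\|_\theta+\|f^0\|_\theta\le\eps ,
\end{equation}
and let $f$ solve the Vlasov equation with field $\Phi$ and datum $\mu+f^0+q$. By Lemma \ref{flow}, $S$ decays faster than any power of $t$. For $k\ne0$ we define
\begin{equation}\label{Hk}
\mathcal H_k^\pm(t)=-\int_t^\infty\mathcal A_\nu^\pm\big[e^{i\omega(s-t)}S(\omega,s)\big]ds,
\end{equation}
\[
\delta_k^\pm=\mathcal A^\pm_\nu[b]-\mathcal H_k^\pm,\qquad \delta_k^G=n\cdot\wh E_k+\frac i{|k|}\int\wh f_k\,dp .
\]
For the zero mode, let $\mathsf M=\int H\nu\,dp$, which is symmetric and positive definite, and set
\begin{equation}\label{H0}
S_0=\int H\big((f-\nu)L\Phi\big)^\wedge_0\,dp,\qquad \mathcal H_0(t)=-\int_t^\infty\mathsf M^{-1/2}\sin\big((s-t)\mathsf M^{1/2}\big)S_0(s)\,ds .
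\end{equation}
Since all functions are real, we keep only one element of each pair $\pm k$. The reduced system is
\begin{align}
&P_\perp\delta_k^\pm(t)=0,\qquad \delta_k^G(t)+i\,n\cdot\big(\delta_k^+(t)-\delta_k^-(t)\big)=0&&(k\ne0,\ t\ge0),\label{R1}\\
&n\cdot\delta_k^\pm(0)=0&&(0<|k|<k_*),\label{R2}\\
&\wh E_0(t)-\mathcal H_0(t)=0,\qquad \int v\wh f_0(0)\,dp+\mathcal H_0'(0)=0&&(t\ge0).\label{R3}
\end{align}

\begin{prop}\label{equiv}
The pair $(f,\Phi)$ solves \eqref{RVM} if and only if \eqref{R1}--\eqref{R3} hold.
\end{prop}

\begin{proof}
Let $k\ne0$. For each pole $\omega_j$, of either sign, put
\[
\delta_j(t)=\mathsf R_j\Big(b(\omega_j,t)+\int_t^\infty e^{i\omega_j(s-t)}S(\omega_j,s)\,ds\Big).
\]
Then $\delta_k^\pm$ is the sum of the $\delta_j$ with $\pm\omega_j>0$. If $\wh\Phi_k$ is $C^1$, then \eqref{beq} and the continuity equation give
\begin{equation}\label{deltaode}
\dot\delta_j=-i\omega_j\delta_j+\mathsf R_j\ell_{\omega_j}\mathcal E,\qquad \dot\delta_k^G=n\cdot\mathcal E_1,
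\end{equation}
where $\mathcal E_1$ is the first component of $\mathcal E$.

Suppose that Maxwell's equations hold. Then $\delta_k^G=0$, and $|\delta_j|$ is constant. By Lemma \ref{flow}(b) and the Riemann--Lebesgue lemma, $\delta_j\to0$ as $t\to\infty$. So $\delta_j=0$, and \eqref{R1}--\eqref{R2} hold.

Conversely, assume \eqref{R1}--\eqref{R2}, and let $\delta=((\delta_j)_j,\delta_k^G)$. We have $\delta=\mathsf L\wh\Phi_k+(\text{a $C^1$ function})$ for a constant matrix $\mathsf L$, and \eqref{R1} reads $\mathsf C\delta=0$ for a constant matrix $\mathsf C$. By Lemma \ref{resolvent}, $\mathsf{CL}$ is within $C\eps$ of the map
\[
(E,B)\mapsto\big(a_T(P_\perp E-\omega_T^{-1}k\times B),\ a_T(P_\perp E+\omega_T^{-1}k\times B),\ n\cdot E\big).
\]
So it is an isomorphism from $\{k\cdot B=0\}$ onto $k^\perp\times k^\perp\times\C$. Hence $\wh\Phi_k$ is $C^1$, and \eqref{deltaode} has the form $\dot\delta=\Lambda\delta+\mathsf L\mathcal E$. Applying $\mathsf C$, we get $\mathcal E=-(\mathsf{CL})^{-1}\mathsf C\Lambda\delta$. Thus $\delta$ solves a homogeneous linear differential equation. At $t=0$ we have $P\delta_k^\pm=0$. So all $\delta_j(0)$ vanish by Lemma \ref{resolvent}(c), and then $\delta_k^G(0)=0$ by \eqref{R1}. It follows that $\delta=0$ and $\mathcal E=0$ for all times. These are Maxwell's equations for the mode $k$.

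For $k=0$, the only equation to be checked is $\partial_t\wh E_0=-j_0$, where $j_0=\int v\wh f_0\,dp$. We have
\[
j_0'=\mathsf M\wh E_0+S_0,\qquad \mathcal H_0''+\mathsf M\mathcal H_0=-S_0 .
\]
If \eqref{R3} holds, then $\partial_t\wh E_0+j_0$ is constant and vanishes at $t=0$. If $\partial_t\wh E_0=-j_0$, then $\wh E_0-\mathcal H_0$ solves $Y''+\mathsf MY=0$ and tends to zero, so it vanishes. This gives \eqref{R3}.
\end{proof}

\subsection{Estimate on the norm \texorpdfstring{$F_z[\Phi]$}{F}}

Given $\Phi$ and a perturbation $\psi$, the linearised Vlasov equation has the solution
\begin{equation}\label{flin}
\wh f^{\,\mathrm{lin}}_k(t)=e^{-ik\cdot vt}\wh\psi_k+\int_0^te^{-ik\cdot v(t-s)}|\varphi'|\,v\cdot\wh E_k(s)\,ds .
\end{equation}
From now on we assume $1.1\lambda\le c_1/2$. Lemma \ref{free} and \eqref{basic} then give, for $k\ne0$ and $z\in[\frac12,1]$,
\begin{equation}\label{linmom}
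M[\wh f_k^{\,\mathrm{lin}}(t)]\le C\big(\|\psi\|_\theta+F_z[\Phi]\big)e^{-z\Omega(k,t)} .
\end{equation}
Let $\mathcal L(\Phi,\psi)$ be the list of the left-hand sides of \eqref{R1}--\eqref{R3}, computed with $\nu=\mu$, with $f^{\mathrm{lin}}$ in place of $f$, and with all terms $\mathcal H$ removed. Such a list consists of functions of $(k,t)$, continuous in $t$, and of finitely many numbers. The entries for $k=0$ are real. We measure the functions by $\sup e^{z\Omega}|\cdot|$ and the numbers by their moduli. This defines a Banach space $Y_z$, and $\|\mathcal L(\Phi,\psi)\|_{Y_z}\le C(F_z[\Phi]+\|\psi\|_\theta)$ by \eqref{linmom}.

\begin{prop}\label{linear}
For $z\in[\frac12,1]$, the map $\mathcal L:X_z\times\mathcal Q\to Y_z$ is bijective, and
\[
F_z[\Phi]+\|q\|_\theta\le C\|\mathcal L(\Phi,q)\|_{Y_z}.
\]
\end{prop}

\begin{proof}
We first find $q$. The entries \eqref{R3} are $\wh E_0(t)$ and $q_0\int v_1^2|\varphi'|dp$. For $0<|k|<k_*$, the entries \eqref{R2} and the value at $t=0$ of the last entry of \eqref{R1} prescribe
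\[
n\cdot b(\pm\omega_L,0)=n\cdot\wh E_k(0)-i\big(|k|q_k\pm\omega_Lq_k'\big),\qquad \delta^G_k(0)=n\cdot\wh E_k(0)+\frac{iq_k}{|k|}\int|\varphi'|\,dp .
\]
Here we used $D_L(\omega_L)=0$. This is an invertible system for $(n\cdot\wh E_k(0),q_k,q_k')$. So $q$ is determined and bounded, and with this $q$ the equations for the entries \eqref{R2} follow from those for \eqref{R1}. By \eqref{linmom}, we can move the contribution of $q$ in \eqref{R1} to the right-hand side.

The sum of the two transverse entries of \eqref{R1}, divided by $2a_T$, and the last entry now take the form
\[
P_\perp\wh E_k+Q_T*P_\perp\wh E_k,\qquad n\cdot\wh E_k+Q_L*(n\cdot\wh E_k),
\]
where $*$ is convolution on $[0,\infty)$. The kernels are scalar by isotropy. By Lemma \ref{free},
\begin{equation}\label{Qbound}
|Q_T(t)|+|Q_L(t)|\le C|k|^{-1}e^{-c_1|kt|^{1/3}} .
\end{equation}
Once $\wh E_k$ is known, the difference of the two transverse entries determines $\wh B_k$. It obeys the required bound by \eqref{linmom}, because $\omega_T\le C|k|$.

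It remains to solve the two Volterra equations. Let $\widetilde Q(\vartheta)=\int_0^\infty e^{i\vartheta t}Q(t)dt$ for $\Im\vartheta\ge0$. By \eqref{flin}, the convolution kernels that act on $\wh E_k$ in $b(\omega)$ and in $\delta_k^G$ have the transforms
\[
\int\frac{v\otimes v\,|\varphi'|\,dp}{(\omega-k\cdot v)(\vartheta-k\cdot v)}\qquad\text{and}\qquad-\frac1{|k|}\int\frac{v\,|\varphi'|\,dp}{\vartheta-k\cdot v}.
\]
Using parity, partial fractions and $D_T(\omega_T)=D_L(\omega_L)=0$, we obtain
\[
1+\widetilde Q_T=\frac{D_T(\vartheta)}{\vartheta^2-\omega_T^2},\qquad 1+\widetilde Q_L=\frac{D_L(\vartheta)}{\vartheta^2}\cdot\frac{\vartheta^2+2ia_L\omega_L\vartheta-\omega_L^2}{\vartheta^2-\omega_L^2},
\]
where the last fraction is omitted if $|k|>k_*$.

Neither function vanishes for $\Im\vartheta\ge0$. Indeed, the quadratic numerator has its roots in the open lower half-plane. By \eqref{DTL}, $D_T/\vartheta$ and $D_L/\vartheta$ have positive imaginary part when $\Im\vartheta>0$. By Plemelj's formula and $\varphi'<0$, the same is true for real $\vartheta$ with $0<|\vartheta|<|k|$. At the origin, $D_T=-|k|^2$ and $D_L/\vartheta^2=1+|k|^{-2}\int|\varphi'|dp$. For real $|\vartheta|\ge|k|$, by (H2) the only zeros are the simple zeros $\pm\omega_T$ and $\pm\omega_L$, which have been divided out.

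We now use Gel'fand's theorem \cite[Chapter 4, Section 4]{GLS}. It states the following. Let $W\ge1$ be a continuous submultiplicative weight on $[0,\infty)$ with $W(0)=1$ and $t^{-1}\log W(t)\to0$. If $Q\in L^1(W\,dt)$ and $1+\widetilde Q\ne0$ on $\{\Im\vartheta\ge0\}$, then $(I+Q*)^{-1}=I+Q^\sharp*$ with $Q^\sharp\in L^1(W\,dt)$. We take $W=e^{c_1|kt|^{1/3}/2}$. By \eqref{Qbound}, the kernels have norm $O(|k|^{-2})$ in $L^1(W\,dt)$. So the Neumann series bounds $Q^\sharp$ for large $k$, and the theorem covers the finitely many other $k$. By \eqref{basic}, convolution with $Q^\sharp$ is bounded for the norm $\sup_te^{z\Omega(k,t)}|\cdot|$, uniformly in $k$.
\end{proof}

\section{Nonlinear Landau damping}\label{sec:nonlin}

The main task is to compare the moments of $f$ with those of $f^{\mathrm{lin}}$, in the same weight as the field. We first estimate the response of the moments to a small change of a low-frequency field. We then remove the frequency restriction and conclude by a fixed point argument.

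In Sections \ref{sec:kernel} and \ref{sec:moments} we fix a symbol $m$, a mode $k\ne0$ and a time $t$. We write $N=N(k,t)$ and $\Omega=\Omega(k,t)$. If $f$ solves the Vlasov equation with field $\Phi$ and datum $\psi$, then $\int m\wh f_k(t)dp$ equals
\[
J(\Phi,\psi)=(2\pi)^{-3}\iint\big(m\,e^{-ik\cdot(y+tv)}\big)\circ U_{t,0}\ \psi\,dy\,dp .
\]
This is linear in $\psi$. We denote derivatives with respect to $\Phi$ by primes.

\subsection{Bound on the response kernel}\label{sec:kernel}

Apply Duhamel's formula to the variational equation of \eqref{ode}, and take the state $u$ at time $t$ as the integration variable. This gives
\[
J'(\Phi,\psi)\Psi=\sum_{l\in\Z^3}\int_0^tK_\Phi(l,s)\wh\Psi_l(s)\,ds,\qquad K_\Phi(l,s)=(2\pi)^{-3}\iint e^{i\phi}A\ \widetilde\psi\circ U_{0,t}\,dy\,dp .
\]
To describe $\phi$ and $A$, write $U_{\tau,t}(u)=(Y,V,W)(\tau)$ and recall \eqref{xizeta}. Then
\[
\phi=-\xi\cdot y-\zeta\cdot v+l\cdot R,\qquad R=Y(s)+sV(s)-y-sv=\int_s^t(\tau-s)\dot V(\tau)\,d\tau .
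\]
The amplitude $A$ is the linear form on $\C^6$ given by
\[
A\,\Xi=-im\,k\cdot(y'+tv')+\nabla_{v,w}m\cdot(v',w'),\qquad (y',v',w')=(DU_{s,t})^{-1}\,\mathcal W(s,U_{s,t})\,\Xi .
\]
We say that $\Phi$ is \emph{low} if $\wh\Phi_j(\tau)=0$ whenever $\Omega(j,\tau)>0.6\,\Omega$.

\begin{prop}\label{kernel}
Let $\lambda$ be small in terms of $\theta$. If $\Phi$ is real and low, with $F_1[\Phi]\le\eps$, then
\[
|K_0(l,s)|\le C\|\psi\|_\theta\,\mathcal K(k,t;l,s),\qquad |K_\Phi(l,s)-K_0(l,s)|\le C\eps^{1/22}\|\psi\|_\theta\,\mathcal K(k,t;l,s).
\]
\end{prop}

\begin{proof}
We may assume that $s<t$ and that \eqref{gevrey} holds with constant one. Put $\Theta=1+|k|(t-s)$. We shall prove
\begin{align}
|K_\Phi-K_0|&\le C\eps\,\Theta\jb{\xi,\zeta},\label{KA}\\
|K_\Phi|&\le C\,\Theta\jb{\xi,\zeta}^{-177},\label{KB}\\
|K_\Phi|&\le C\,\Theta\,e^{-1.1\kappa\Omega}.\label{KC}
\end{align}
The last two bounds also apply to $K_0$, and hence to $K_\Phi-K_0$. The proposition follows by taking geometric means, with exponents $(0,\frac1{11},\frac{10}{11})$ and $(\frac1{22},\frac1{22},\frac{10}{11})$.

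\medskip\noindent\emph{Step 1: proof of \eqref{KA}.}
By \eqref{flowest}, $(y',v',w')=\mathcal W(s,u)\Xi+O(\eps\varrho\jb s^{-3}|\Xi|)$ in every $C^j$. Since $\varrho\jb t\le2(t-s)\jb s$, it follows that $y'+tv'=(t-s)(HL\Xi+O(\eps|\Xi|))$. With \eqref{denom}, we get at physical points
\begin{equation}\label{Abound}
|\partial^\alpha A|\le C_\alpha\Theta\,w^{-6-2|\alpha|},\qquad |A-A_{\Phi=0}|\le C\eps\,\Theta\,w^{-6}.
\end{equation}
Also $\|R\|_{C^j}\le C_j\eps\varrho\jb s^{-3}$. Put $\iota=\varrho/(t-s)$. By \eqref{xizeta},
\begin{equation}\label{lsplit}
\varrho\,l=\iota\,\zeta-(\iota s+\varrho)\,\xi,\qquad \iota\le\min\{1,C\jb s/\jb t\}.
\end{equation}
Therefore
\begin{equation}\label{lR}
\|l\cdot R\|_{C^j}\le C_j\eps\,(|\xi|+|\zeta|).
\end{equation}
Finally, Lemma \ref{flow}(a) shows that $\widetilde\psi\circ U_{0,t}$ and its derivatives are $O(e^{-\theta\gamma})$, and that $|\widetilde\psi\circ U_{0,t}-\widetilde\psi|\le C\eps e^{-\theta\gamma}$. These bounds give \eqref{KA}.

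\medskip\noindent\emph{Step 2: the phase is not stationary.}
Choose unit vectors $e,e'$ with $\zeta=|\zeta|e$ and $\xi=|\xi|e'$. For $0<\beta\le1$, let
\[
\mathcal X=e'\cdot\nabla_y+\beta\,\mathcal Y,\qquad \mathcal Y=\big(e-(e\cdot v)v\big)\cdot\nabla_v-(e\cdot v)\,w\,\partial_w .
\]
The field $\mathcal Y$ is the gradient of $e\cdot v$ on $S^3$. In terms of $p$ it is the Lorentz boost $\gamma\,e\cdot\nabla_p$. Put $\mathsf d^2=1-(e\cdot v)^2$. On $S^3$ we have $\mathcal Y(e\cdot v)=|\mathcal Y|^2=\mathsf d^2\ge w^2$, and $\mathsf d$ is comparable to the distance to the two points $(\pm e,0)$.

Along a trajectory on $S^3$,
\[
|e\cdot\dot V|=\big|W\,(e-(e\cdot V)V)\cdot L\Phi\big|\le|L\Phi|\,\mathsf d^2 .
\]
So $\mathsf d$ changes by a bounded factor, and $|e\cdot R|\le C\eps\varrho\jb s^{-3}\mathsf d^2$. Thus the restriction of $e\cdot R$ to $\T^3\times S^3$ vanishes to second order on $\T^3\times\{(\pm e,0)\}$. Taylor's formula and the $C^3$ bound on $R$ give $|\mathcal X(e\cdot R)|\le C\eps\varrho\jb s^{-3}\mathsf d^2$. With \eqref{lsplit}, we conclude that
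\begin{equation}\label{nonstat}
-\mathcal X\phi\ge(1-C\eps)|\xi|+\Big(\beta-\frac{C\eps}{\jb t}\Big)|\zeta|\,\mathsf d^2\qquad\text{on }\T^3\times S^3 .
\end{equation}
Take $\beta=1$. Then $|\mathcal X\phi|\ge\frac12w^2(|\xi|+|\zeta|)$, while $|\mathcal X^j\phi|\le C_j(|\xi|+|\zeta|)$ for $j\geq1$ by \eqref{lR}. The divergence of $\mathcal X$ with respect to $dy\,dp$ is $e\cdot v$. If $|\xi|+|\zeta|\ge1$, we integrate by parts $177$ times along $\mathcal X$. All powers of $\gamma$ are absorbed by $e^{-\theta\gamma}$, and we obtain \eqref{KB}. If $|\xi|+|\zeta|<1$, \eqref{KB} is immediate.

\medskip\noindent\emph{Step 3: complex contours.}
For \eqref{KC} we may assume $\kappa>0$. Then $\Omega(l,s)\le2\Omega$, and so $|l|\le N(l,s)^2\le5N^2$.

Extend $\widetilde\psi$ to complex arguments by
\[
\widetilde\psi_N(u+ih)=\sum_{|\alpha|\le N}\partial^\alpha\widetilde\psi(u)\frac{(ih)^\alpha}{\alpha!},\qquad u\in\mathcal O,\ h\in\R^7 .
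\]
In $\bar\partial\widetilde\psi_N$ only the terms with $|\alpha|=\lfloor N\rfloor$ survive. Hence, by \eqref{gevrey}, there is $c_0=c_0(\theta)\le1/10$ such that
\begin{equation}\label{almost}
|\widetilde\psi_N(u+ih)|\le2e^{-\theta/w},\qquad|\bar\partial\widetilde\psi_N(u+ih)|\le Ce^{-N}\qquad\text{if }|h|\le2c_0/N .
\end{equation}

Let $\Gamma_0$ be the set of points of $\T^3\times S^3$ with $w\ge1/(2N)$. For $0\le\varsigma\le\sigma$, we move $u\in\Gamma_0$ to a point $u_\varsigma$ of the complex quadric $v\cdot v+w^2=1$. We call the image $\Gamma_\varsigma$. There are two cases.
\begin{itemize}
\item[(I)] If $t\le|k|^{1/2}$, then $|k|=N^2$. Let $\sigma=1.2\,\Omega/N^2$ and $\beta=1/(100\jb t)$. Let $u_\varsigma=\exp(-i\varsigma\mathcal X)u$ be the flow of $\mathcal X$ at imaginary time. Since $|\mathcal Y|\le2$ near $S^3$, we have $|\Im(y_\varsigma+\tau v_\varsigma)|\le1.02\,\sigma$ for $0\le\tau\le t$.
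\item[(II)] If $t>|k|^{1/2}$, then $|k|t=N^3$. Let $\sigma=1.2\,\Omega/N^3$, $y_\varsigma=y$, $v_\varsigma=v-i\varsigma e$ and $w_\varsigma=(1-v_\varsigma\cdot v_\varsigma)^{1/2}$. Then $|w_\varsigma-w|\le3\sigma/w\le6N\sigma$ and $|\Im(y_\varsigma+\tau v_\varsigma)|\le\tau\sigma$.
\end{itemize}
In both cases $|u_\varsigma-u|\le10\lambda/N$. We require $10\lambda\le c_0$.

Suppose that $\Omega(j,\tau)\le0.6\,\Omega$ and $\tau\le t$. By \eqref{basic}, $N(j,\tau)/N\le1.1\,\Omega(j,\tau)/\Omega\le0.66$. Recall that $|j|\le N(j,\tau)^2$ and $|j|\tau\le N(j,\tau)^3$. In both cases we get
\begin{equation}\label{strip}
|j|\,|\Im(y_\varsigma+\tau v_\varsigma)|\le1.02\cdot1.2\,\Omega\,\frac{N(j,\tau)^2}{N^2}\le0.9\,\Omega(j,\tau).
\end{equation}

\medskip\noindent\emph{Step 4: complex characteristics.}
A low field has finitely many modes, so $\mathcal V(\tau,\cdot)$ is entire. Fix $u_\varsigma\in\Gamma_\varsigma$. Let $\mathcal U_\tau$ be the set of complex points $(y,v,w)$ with
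\[
|(v,w)|\le2,\qquad|\Im(y+\tau v)|\le|\Im(y_\varsigma+\tau v_\varsigma)|+\frac\lambda{20N}.
\]
Every mode of $\Phi(\tau)$ has $|j|\le N\,\Omega(j,\tau)/\lambda$. By \eqref{strip}, $|j||\Im(y+\tau v)|\le0.95\,\Omega(j,\tau)$ on $\mathcal U_\tau$. Therefore $\mathcal V(\tau)$ and its derivatives are $O(\eps\jb\tau^{-10})$ on $\mathcal U_\tau$. This set is convex and invariant under conjugation, and $\mathcal V$ is real at real points. So $|\Im\mathcal V(\tau,u)|\le C\eps\jb\tau^{-10}|\Im u|$ on $\mathcal U_\tau$. As long as the backward trajectory from $u_\varsigma$ stays in these sets, Gr\"onwall's lemma gives
\begin{equation}\label{imflow}
|U_{\tau,t}(u_\varsigma)-u_\varsigma|\le C\eps,\qquad\big|\Im\big(U_{\tau,t}(u_\varsigma)-u_\varsigma\big)\big|\le\frac{C\eps}{N\jb\tau^4}.
\end{equation}
For small $\eps$, this keeps the trajectory in the interior of $\mathcal U_\tau$. Hence \eqref{imflow} holds for all $\tau\in[0,t]$.

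It follows that $U_{\tau,t}$, $R$ and $A$ are holomorphic near the contours, and that the derivative bounds \eqref{flowest} hold at their points. Let $w$ be the last coordinate of the real point $u$. Then $|u_\varsigma-u|\le w/5$, and the last coordinate of $U_{0,t}(u_\varsigma)$ has real part in $(0,2w]$. By \eqref{denom}, \eqref{almost} and the argument for \eqref{Abound}, at $u_\varsigma$ we have
\begin{equation}\label{oncontour}
|A|\le C\Theta\,w^{-6},\qquad|\widetilde\psi_N\circ U_{0,t}|\le2e^{-\theta/(2w)},\qquad|\Im R|\le\frac{C\eps}{N\jb s^3}.
\end{equation}

\medskip\noindent\emph{Step 5: proof of \eqref{KC}.}
We claim that
\begin{equation}\label{imphi}
\Im\phi\ge-C-C\eps N\ \text{ on every }\Gamma_\varsigma,\qquad\Im\phi\ge1.1\kappa\Omega-C\ \text{ on }\Gamma_\sigma .
\end{equation}
In case (I), $|\mathcal X^2\phi|\le C(\beta^2|\zeta|+|l|)\le CN^2$ on the contours, and $\sigma\le C/N$. Taylor's formula and \eqref{nonstat} give
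\[
\Im\phi(u_\varsigma)\ge-\varsigma\,\mathcal X\phi(u)-C\ge(1-C\eps)\varsigma|\xi|-C .
\]
Since $\sigma|\xi|\ge1.2\kappa\Omega$, the claim follows. In case (II), \eqref{oncontour} gives
\[
\Im\phi(u_\varsigma)\ge\varsigma|\zeta|-C\eps N\jb s^{-3},
\]
and $\sigma|\zeta|\ge1.2\kappa\Omega$. If $\kappa\ge1/2$, the last term is at most $0.1\kappa\Omega$ in size. If $\kappa<1/2$, then $|l|s\ge N^3/2$, so $s\ge N/10$ and the last term is bounded. This proves \eqref{imphi}.

Let $\chi$ be a smooth cutoff that vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. In the complex coordinates $(y,v)$, consider the $6$-form
\[
e^{i\phi}A\ \big(\widetilde\psi_N\circ U_{0,t}\big)\,\chi(N\Re w)\,w^{-5}\,dy\wedge dv .
\]
It vanishes near the boundary of each $\Gamma_\varsigma$. Its integral over $\Gamma_0$ is $(2\pi)^3K_\Phi+O(\Theta e^{-\theta N/4})$. The maps $u\mapsto u_\varsigma$ have bounded derivatives in the coordinates $(y,v)$. So, by \eqref{oncontour} and \eqref{imphi}, its integral over $\Gamma_\sigma$ is $O(\Theta e^{-1.1\kappa\Omega})$.

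By Stokes' formula, the two integrals differ by the integral of the exterior derivative over a chain of bounded volume. Only $\bar\partial\widetilde\psi_N$ and $\chi'$ contribute to this derivative. Where $\chi'\ne0$, the factor $e^{-\theta/(2w)}$ in \eqref{oncontour} is at most $e^{-\theta N/5}$. With $c_2=\min\{1,\theta/5\}$, the difference is thus bounded by
\[
C\Theta N^Ce^{C\eps N}e^{-c_2N}\le C\Theta e^{-c_2N/2}.
\]
If $1.21\lambda\le c_2/2$, all these errors are $O(\Theta e^{-1.1\Omega})$. Since $\kappa\le1$, this proves \eqref{KC}.
\end{proof}

The conditions $1.1\lambda\le c_1/2$, $10\lambda\le c_0$ and $1.21\lambda\le c_2/2$ define $\lambda_0$.

\subsection{Bound on the moments}\label{sec:moments}

Assume \eqref{small}. Let $f$ solve the Vlasov equation with field $\Phi$ and datum $\psi=\mu+f^0+q$. Let $f^{\mathrm{lin}}$ be given by \eqref{flin} with the same field and the perturbation $f^0+q$. When we compare two triples $(\Phi_i,q_i,f_i^0)$ that satisfy \eqref{small}, $\Delta$ is the distance \eqref{Delta}.

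\begin{prop}\label{moments}
For $k\ne0$, the remainder $r_k=\wh f_k-\wh f_k^{\,\mathrm{lin}}$ satisfies
\[
M[r_k(t)]\le C\eps^{23/22}|k|e^{-\Omega(k,t)},\qquad M[r_{1,k}(t)-r_{2,k}(t)]\le C\eps^{1/22}\Delta\,|k|e^{-\Omega(k,t)/2}.
\]
\end{prop}

\begin{proof}
Let $J_2(\Phi,\psi)=J(\Phi,\psi)-J(0,\psi)-J'(0,\psi)\Phi$. Then
\begin{equation}\label{rsplit}
\int m\,r_k(t)\,dp=J_2(\Phi,\psi)+J'(0,\psi-\mu)\Phi .
\end{equation}
Consider first an arbitrary $\psi$ with $\|\psi\|_\theta\le1$, and omit it from the notation. Proposition \ref{kernel} and Lemma \ref{echo} give, for $z\in[\frac12,1]$ and low $\Phi$,
\begin{equation}\label{Jlow}
|J'(0)\Psi|\le C|k|e^{-z\Omega}F_z[\Psi],\qquad|J_2'(\Phi)\Psi|\le C\eps^{1/22}|k|e^{-z\Omega}F_z[\Psi].
\end{equation}
For any $\Phi$ with $F_1[\Phi]\le\eps$, Lemma \ref{flow}(a) and $|k|\jb t\le2N^3$ give the crude bound
\begin{equation}\label{crude}
|J''(\Phi)(\Psi_1,\Psi_2)|\le CN^6F_{1/20}[\Psi_1]\,F_{1/20}[\Psi_2].
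\end{equation}
Split $\Phi=\Phi^{\mathrm{lo}}+\Phi^{\mathrm{hi}}$, where $\Phi^{\mathrm{lo}}$ keeps the coefficients with $\Omega(j,\tau)\le0.6\,\Omega$. Then $F_{1/20}[\Phi^{\mathrm{hi}}]\le\eps e^{-0.57\Omega}$. By Taylor's formula and \eqref{crude},
\[
J_2(\Phi)=\int_0^1J_2'(\tau\Phi^{\mathrm{lo}})\Phi^{\mathrm{lo}}\,d\tau+J_2'(\Phi^{\mathrm{lo}})\Phi^{\mathrm{hi}}+O\big(\eps^2N^6e^{-1.14\Omega}\big).
\]
So \eqref{Jlow} with $z=1$ yields $|J_2(\Phi)|\le C\eps^{23/22}|k|e^{-\Omega}$. In the same way, with $z=1/2$,
\[
|J_2'(\Phi)\Psi|\le|J_2'(\Phi^{\mathrm{lo}})\Psi|+C\eps N^6e^{-0.57\Omega}F_{1/20}[\Psi]\le C\eps^{1/22}|k|e^{-\Omega/2}F_{1/2}[\Psi].
\]
We integrate this along the segment from $\Phi_1$ to $\Phi_2$. Both claims now follow from \eqref{rsplit}, the first bound in \eqref{Jlow}, and linearity in $\psi$.
\end{proof}

Together with \eqref{linmom}, this gives for $k\ne0$
\begin{equation}\label{fmom}
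M[\wh f_k(t)]\le C\eps|k|e^{-\Omega(k,t)},\qquad M[\wh f_{1,k}(t)-\wh f_{2,k}(t)]\le C\Delta|k|e^{-\Omega(k,t)/2}.
\end{equation}

\subsection{Bound on \texorpdfstring{$F_z[\Phi]$}{F}}

We now choose $\nu$ to be the average of $f_\infty$ over $\T^3$. The functions $f(t)$ and $g(t)$ have the same spatial average. So Lemma \ref{flow}(b) gives
\begin{equation}\label{nu}
|\nu-\mu|_*\le C\eps,\qquad M[\wh f_0(t)-\nu]\le C\eps e^{-\lambda t^{1/3}/4},
\end{equation}
and the same bounds hold for differences, with $\Delta$ in place of $\eps$. With this $\nu$, we write the list of the left-hand sides of \eqref{R1}--\eqref{R3} as
\[
\mathcal L(\Phi,q)+\mathcal L(0,f^0)+\mathcal N(\Phi,q,f^0).
\]

\begin{prop}\label{Nbound}
Under \eqref{small},
\[
\|\mathcal N\|_{Y_1}\le C\eps^{23/22},\qquad\|\mathcal N_1-\mathcal N_2\|_{Y_{1/2}}\le C\eps^{1/22}\Delta .
\]
\end{prop}

\begin{proof}
There are three kinds of terms in $\mathcal N$.

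The first come from replacing $f^{\mathrm{lin}}$ by $f$. They are bounded by $C|k|^{-1}M[r_k]$, and Proposition \ref{moments} applies.

The second come from replacing $\mu$ by $\nu$ in $\mathcal A^\pm_\nu[b]$. This expression is linear in $(\wh\Phi_k,\wh f_k)$. By Lemma \ref{resolvent}(b) and the definition of $\ell_\omega$, changing $\nu_1$ into $\nu_2$ changes it by at most
\[
C|\nu_1-\nu_2|_*\big(|\wh\Phi_k|+|k|^{-1}M[\wh f_k]\big).
\]
By \eqref{fmom} and \eqref{nu}, these terms are $O(\eps^2)$ in $Y_1$, and their differences are $O(\eps\Delta)$ in $Y_{1/2}$.

The third are the terms $\mathcal H$. Here we use the algebra property. Both $S$ for $k\ne0$ and $S_0$ for $k=0$ are bounded at time $s$ by
\[
\frac C{[k]}\Big(|\wh\Phi_k|\,M[\wh f_0-\nu]+\sum_{l\ne0}|\wh\Phi_{k-l}|\,M[\wh f_l]\Big)\le C\eps^2e^{-\Omega(k,s)}e^{-\lambda s^{1/3}/16},
\]
by \eqref{nu}, \eqref{fmom} and Lemma \ref{algebra}. Since $\Omega(k,s)\ge\Omega(k,t)$ for $s\ge t$, \eqref{Hk} and Lemma \ref{resolvent}(b) give
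\[
|\mathcal H_k^\pm(t)|\le C\eps^2e^{-\Omega(k,t)}\int_t^\infty\jb s\,e^{-\lambda s^{1/3}/16}ds\le C\eps^2e^{-\Omega(k,t)} .
\]
The source is bilinear in $\Phi$ and $f-\nu$. By Lemma \ref{algebra} with $z=1/2$, the difference of two sources is therefore at most $C\eps\Delta\,e^{-\Omega(k,s)/2}e^{-\lambda s^{1/3}/16}$. With the second bound of Lemma \ref{resolvent}(b), the differences of $\mathcal H^\pm_k$ are $O(\eps\Delta)$ in $Y_{1/2}$. The same argument applies to $\mathcal H_0$ and $\mathcal H_0'$. Indeed, $\mathsf M^{-1/2}\sin(\tau\mathsf M^{1/2})$ and $\cos(\tau\mathsf M^{1/2})$ are bounded, and by Duhamel's formula they are Lipschitz in $\mathsf M$ with constant $C\jb\tau$.
\end{proof}

\subsection{Proof of the theorems and asymptotic behaviour}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{equiv} and \ref{linear}, a small pair $(\Phi,q)\in X_1\times\mathcal Q$ gives a solution of \eqref{RVM} if and only if it is a fixed point of
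\[
\mathcal T(\Phi,q)=-\mathcal L^{-1}\big(\mathcal L(0,f^0)+\mathcal N(\Phi,q,f^0)\big).
\]
Let $\mathcal B_\rho=\{F_1[\Phi]+\|q\|_\theta\le\rho\}$. This ball is complete for the norm of $X_{1/2}\times\mathcal Q$. By Propositions \ref{linear} and \ref{Nbound}, there is $C_0\ge1$ such that $\mathcal T$ maps $\mathcal B_\rho$ into the ball of radius
\[
C_0\|f^0\|_\theta+C\big(\rho+\|f^0\|_\theta\big)^{23/22}.
\]
Its Lipschitz constant in $X_{1/2}\times\mathcal Q$ is at most $C(\rho+\|f^0\|_\theta)^{1/22}$. Hence there is $\eps_2(\lambda)>0$ such that $\mathcal T$ is a contraction of $\mathcal B_\rho$, with constant $1/2$, whenever $2C_0\|f^0\|_\theta\le\rho\le\eps_2(\lambda)$. So $\mathcal T$ has exactly one fixed point in $\mathcal B_{\eps_2(\lambda)}$, and it satisfies
\[
F_1[\Phi]+\|q\|_\theta\le2C_0\|f^0\|_\theta .
\]
The field is smooth in $x$, and Maxwell's equations show that it is $C^1$ in $t$. The solution is thus classical. As $\Omega\ge\lambda N$, we get \eqref{damped} with $C\|f^0\|_\theta$ in place of $\eps_1$. Subtracting two fixed point equations and using Proposition \ref{Nbound} gives (iii).

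For uniqueness, take $\eps_1=\frac12\eps_2(\lambda/1.1)$, and $\eps_0$ small enough for both parameters $\lambda$ and $\lambda/1.1$. A solution that satisfies \eqref{damped} has $\wh B_0=0$, because $\wh B_0$ is constant. By \eqref{basic}, it lies in the ball $\mathcal B_{\eps_2(\lambda/1.1)}$ built with the parameter $\lambda/1.1$. It is therefore the unique fixed point in that ball. This proves (i).

The decay in $C^j(\T^3)$ follows by summing \eqref{damped} in $k$, and \eqref{scatter} is Lemma \ref{flow}(b). In particular, $f(t,x,p)-f_\infty(x-tv,p)\to0$ in $L^2$. For $k\ne0$, the function $e^{-itk\cdot v}\wh{(f_\infty)}_k$ tends weakly to zero in $L^2(dp)$, by the Riemann--Lebesgue lemma in the variable $v$. Hence $f(t)$ converges weakly to $\nu$, which completes (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rvp}]
We restrict $X_z$ to the fields with $B=0$, $\wh E_0=0$ and $P_\perp\wh E_k=0$, and we take $q=0$. The field equation of (RVP) is then $\delta_k^G=0$ for all $k\ne0$. Since $k_*<1$, its linear part is the Volterra equation with $1+\widetilde Q_L=D_L/\vartheta^2$, which was inverted in the proof of Proposition \ref{linear}. Its nonlinear part is $i|k|^{-1}\int r_k\,dp$, which is estimated in Proposition \ref{moments}. The contraction argument above and the proof of (ii) apply without change.
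\end{proof}

\end{document}
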